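\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\pf}{\mathfrak{p}}
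\newcommand{\tf}{\mathfrak{t}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Anosov representations and invariant convex domains]{Anosov representations and invariant convex domains: a classification and two rigidity theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $d \geq 3$ we determine the torsion-free word hyperbolic groups for which every projective Anosov representation into $\PGL_d(\Rb)$ is convex cocompact. This completes a theorem of Zimmer and adds a new family of groups to it. We also show that a torsion-free group with a projective Anosov representation into $\PGL_d(\Rb)$ has a convex cocompact one in the same dimension, and we construct invariant convex domains for one-ended transverse groups which need not be hyperbolic.

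We then prove two rigidity theorems. First, the Poincar\'e series of any discrete group of automorphisms of a properly convex domain in $\Pb(\Rb^d)$ converges at the exponent $d-2$, unless the domain is an ellipsoid. Second, the limit set of a Zariski dense group is never a proper $C^2$ submanifold of a flag manifold. As a consequence, irreducible projective Anosov representations with $C^2$ limit set come from cocompact lattices in rank one Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

A discrete subgroup of a rank one simple Lie group is convex cocompact when it acts cocompactly on a non-empty closed convex subset of the symmetric space. In higher rank, the role of these groups is played by the Anosov representations of Labourie~\cite{L} and Guichard-Wienhard~\cite{GW}. Their definition is dynamical, but convexity can often be recovered in real projective space.

Throughout the paper $d \geq 3$. For $g \in \PGL_d(\Rb)$ we write $\sigma_1(g) \geq \dots \geq \sigma_d(g)$ for the singular values of a lift with determinant $\pm 1$. By~\cite{KLP,BPS}, the following definition agrees with the original one.

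\begin{definition}
A representation $\rho : \Gamma \rightarrow \PGL_d(\Rb)$ of a finitely generated group is \emph{projective Anosov} if there are $C,\kappa>0$ such that
\begin{align*}
\frac{\sigma_1}{\sigma_2}(\rho(\gamma)) \geq \frac{1}{C} e^{\kappa \abs{\gamma}}
\end{align*}
for all $\gamma \in \Gamma$, where $\abs{\gamma}$ is the word length.
\end{definition}

\begin{definition}
An infinite discrete subgroup of $\PGL_d(\Rb)$ is \emph{strongly convex cocompact} if it preserves a strictly convex domain $\Omega \subset \Pb(\Rb^d)$ with $C^1$ boundary and acts cocompactly on a non-empty closed convex subset of $\Omega$. We use the same term for a representation with finite kernel and such an image.
\end{definition}

This is equivalent to the existence of a regular convex cocompact action in the sense of Zimmer~\cite{Z}, see~\cite[Theorem 1.15]{DGK2}. The two definitions are linked by the following theorem, which Zimmer obtained independently for irreducible groups.

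\begin{theorem}[{Danciger-Gu\'eritaud-Kassel~\cite[Theorem 1.4]{DGK2}}]\label{thm:DGK}
An infinite discrete subgroup of $\PGL_d(\Rb)$ is strongly convex cocompact if and only if it preserves a properly convex domain and its inclusion is projective Anosov.
\end{theorem}

Zimmer asked which conditions on $\Gamma$ or $\rho$ force a projective Anosov representation to be convex cocompact~\cite[Question 1.17]{Z} and gave a sufficient condition. His irreducibility assumption was later removed by Islam and Zimmer.

\begin{theorem}[{Zimmer~\cite[Theorem 1.25]{Z}, Islam-Zimmer~\cite[Proposition 5.3]{IZ}}]\label{thm:Z}
Let $\Gamma$ be a non-elementary word hyperbolic group, commensurable neither to a non-trivial free product nor to a closed surface group. Then all projective Anosov representations of $\Gamma$ are strongly convex cocompact.
\end{theorem}

For the remaining groups, Zimmer obtains a convex cocompact action inside the symmetric square~\cite[Theorem 1.10 and Corollary 1.30]{Z}, which can raise the dimension from $d$ to $d(d+1)/2$. Our main result removes this loss of dimension, at the cost of changing the representation. It also replaces the sufficient condition in Theorem~\ref{thm:Z} by a necessary and sufficient one. Surfaces are not assumed to be orientable.

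\begin{theorem}\label{thm:main}(see Section~\ref{sec:main})
Suppose $\Gamma$ is a torsion-free non-elementary word hyperbolic group which has a projective Anosov representation into $\PGL_d(\Rb)$. Then:
\begin{enumerate}
\item $\Gamma$ has a strongly convex cocompact representation into $\PGL_d(\Rb)$.
\item Every projective Anosov representation $\Gamma \rightarrow \PGL_d(\Rb)$ is strongly convex cocompact if and only if neither of the following holds:
\begin{enumerate}
\item $\Gamma$ is a non-trivial free product,
\item $\Gamma \cong \pi_1(S)$, where $S$ is a closed hyperbolic surface and $d \cdot \chi(S)$ is even.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item Surfaces of odd Euler characteristic, in odd dimensions, form a family missing from Theorem~\ref{thm:Z}. Part (2) says that among torsion-free groups there is no other.
\item Particular Anosov representations with no invariant properly convex domain appear in~\cite[Example 1.24]{Z} and~\cite{DGK1,DGK2}. Here one is constructed for every free product, in every dimension in which the group has an Anosov representation.
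\item For representations into $\SL_3(\Rb)$ and $\SL_4(\Rb)$, part (1) follows from the classification of Canary and Tsouvalas~\cite{CT}.
\item We do not classify groups with torsion. By Selberg's lemma, the theorem applies to a finite index subgroup of the image of any projective Anosov representation of a non-elementary group.
\end{enumerate}
\end{remark}

\subsection{When the group is not word hyperbolic}

The images of projective Anosov and relatively Anosov representations, and all their infinite subgroups, belong to the class of \emph{transverse} groups. A transverse group has a limit set $\Lambda$ and an embedding $\xi : \Lambda \rightarrow \Pb(\Rb^d)$, see Section~\ref{sec:prelim}. The existence of an invariant domain extends to this class.

\begin{theorem}\label{thm:transverse}(see Section~\ref{sec:domain})
Suppose $\Gamma \leq \PGL_d(\Rb)$ is transverse and either
\begin{enumerate}
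\item $\Lambda$ is connected and is neither a point nor a circle, or
\item $\Gamma$ is finitely generated, one-ended, and not virtually the fundamental group of a closed hyperbolic surface.
\end{enumerate}
Then $\Gamma$ preserves a properly convex domain in $\Pb(\Rb^d)$.
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item Case (1) is a modest extension of a result of Tsouvalas and Zhu~\cite[Proposition 2.12]{TZ} for relatively Anosov groups.
\item Transversality is needed. The integer translations of an affine chart of $\Pb(\Rb^3)$ form a one-ended group on which $\sigma_1/\sigma_2 \rightarrow \infty$, and they preserve no properly convex domain.
\end{enumerate}
\end{remark}

\subsection{Entropy rigidity}

Suppose $\Omega \subset \Pb(\Rb^d)$ is a properly convex domain with Hilbert metric $d_\Omega$, normalized so that an ellipsoid has curvature $-1$. Given a discrete group $\Gamma \leq \Aut(\Omega)$ and $o \in \Omega$, let $\delta_\Gamma$ be the critical exponent of the Poincar\'e series
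\begin{align*}
Q_\Gamma(s) = \sum_{\gamma \in \Gamma} e^{-s\, d_\Omega(o,\gamma o)}.
\end{align*}
Work of Tholozan~\cite{Tho} gives $\delta_\Gamma \leq d-2$. The equality case was analyzed by Crampon~\cite{Cra} for cocompact actions on strictly convex domains, by Barthelm\'e, Marquis, and Zimmer~\cite{BMZ} for actions of finite covolume, and by Zimmer for Anosov groups.

\begin{theorem}[{Zimmer~\cite[Theorem 1.35 and Proposition 7.1]{Z}}]
If $\Gamma \leq \Aut(\Omega)$ is irreducible and projective Anosov, and $\delta_\Gamma = d-2$, then $\Gamma$ is conjugate to a cocompact lattice in $\PO(1,d-1)$.
\end{theorem}

We prove a statement which assumes only that the group is discrete.

\begin{theorem}\label{thm:entropy}(see Section~\ref{sec:entropy})
Suppose $\Omega \subset \Pb(\Rb^d)$ is a properly convex domain which is not an ellipsoid. Then $Q_\Gamma(d-2) < \infty$ for every discrete group $\Gamma \leq \Aut(\Omega)$.
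\end{theorem}

\begin{corollary}\label{cor:entropy}
Suppose $\Omega \subset \Pb(\Rb^d)$ is a properly convex domain, $\Gamma \leq \Aut(\Omega)$ is discrete, and either
\begin{enumerate}
\item $\Gamma$ acts cocompactly on a non-empty closed convex subset of $\Omega$, or
\item $\Gamma$ is non-elementary and relatively projective Anosov.
\end{enumerate}
Then $\delta_\Gamma = d-2$ if and only if $\Gamma$ is conjugate to a lattice in $\PO(1,d-1)$.
\end{corollary}

\begin{remark}
In the corollary, $\Gamma$ is not assumed to be irreducible, word hyperbolic, or of finite covolume. A different entropy rigidity theorem, for Anosov groups whose limit set is a Lipschitz manifold, was recently proved by Kim and Zimmer~\cite{KZ}.
\end{remark}

\subsection{Regularity rigidity}

Limit sets of projective Anosov representations can be $C^1$ submanifolds, but more regularity is exceptional. Benoist~\cite{B04} showed this for divisible convex domains, and Potrie and Sambarino~\cite{PS} for Hitchin representations. When the limit set is a $k$-dimensional $C^2$ submanifold and both $\rho$ and $\wedge^{k+1}\rho$ are irreducible, Zimmer~\cite[Theorem 1.46]{Z} proved an identity between eigenvalues. He deduced that the image is not Zariski dense in $\PGL_d(\Rb)$. See~\cite{ZZ} for further developments. We drop the assumption on $\wedge^{k+1}\rho$ and identify the groups which occur.

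\begin{theorem}\label{thm:C2}(see Section~\ref{sec:regularity})
Suppose $\Gamma$ is a non-elementary word hyperbolic group and $\rho : \Gamma \rightarrow \PGL_d(\Rb)$ is an irreducible projective Anosov representation whose limit set in $\Pb(\Rb^d)$ is a $C^2$ submanifold. Then this limit set is an orbit of a connected simple Lie group $G \leq \SL_d(\Rb)$ of real rank one, and a finite index subgroup of $\rho(\Gamma)$ is the image of a cocompact lattice in $G$.
\end{theorem}

This follows from a result in which the group need not be Anosov, or even discrete.

\begin{theorem}\label{thm:flag}(see Section~\ref{sec:regularity})
Suppose $G$ is the identity component of a semisimple real algebraic group, $P \leq G$ is a parabolic subgroup, and $\Gamma \leq G$ is Zariski dense. Assume that the limit set of $\Gamma$ in $G/P$ is a $C^2$ submanifold, or that $P$ is minimal and this limit set is a $C^1$ submanifold. Then the limit set is all of $G/P$.
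\end{theorem}

\begin{remark}
For minimal $P$, smooth submanifolds were excluded by Edwards, Lee, and Oh~\cite[Lemma 2.11]{ELO}. The point of Theorem~\ref{thm:flag} is the number of derivatives. For general $P$ one cannot replace $C^2$ by $C^1$, as Zariski dense Hitchin representations show~\cite{L}.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Some notation}

We use the Euclidean norm on $\Rb^d$, the induced operator norms, the standard basis $e_1,\dots,e_d$, and its dual basis $e_1^*,\dots,e_d^*$. Given $u \in \Rb^d$ and $f \in \Rb^{d*}$, the map $w \mapsto f(w)u$ is denoted by $u \otimes f$. The group of matrices with determinant $\pm 1$ is $\SL_d^\pm(\Rb)$. A \emph{lift} of a subgroup of $\PGL_d(\Rb)$ is a homomorphic section $\gamma \mapsto \wt{\gamma} \in \SL^\pm_d(\Rb)$.

\subsection{Transverse groups}

Suppose $\Gamma \leq \PGL_d(\Rb)$ is infinite and $\frac{\sigma_1}{\sigma_2}(\gamma) \rightarrow \infty$ as $\gamma$ leaves every finite set. Taking inverses, the same holds for $\sigma_{d-1}/\sigma_d$. So for all but finitely many $\gamma$ we can define $F(\gamma) \in \Pb(\Rb^d) \times \Pb(\Rb^{d*})$ as follows: its first entry is the longest axis of the image of the unit ball under $\gamma$, and the kernel of its second entry is the span of the $d-1$ longest axes.

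For distinct elements $\gamma_n$ we write $\gamma_n \rightarrow x$ when $F(\gamma_n) \rightarrow x$. The \emph{limit set} $\Lambda$ is the compact set of all such limits. We write $x = (\xi(x),\eta(x))$, so that $\xi(x) \subset \ker\eta(x)$.

Any sequence of distinct elements has a subsequence with $\gamma_n \rightarrow x$ and $\gamma_n^{-1} \rightarrow y$. In this case the singular value decomposition gives
\begin{align}\label{eq:limits}
\gamma_n \rightarrow [\xi(x) \otimes \eta(y)] \quad \text{and} \quad \gamma_n^{-1} \rightarrow [\xi(y) \otimes \eta(x)]
\end{align}
in $\Pb(\End(\Rb^d))$. It follows that $s\gamma_n \rightarrow sx$ and $\gamma_n s \rightarrow x$ for each $s \in \Gamma$.

\begin{definition}
Such a group $\Gamma$ is \emph{transverse} if $\xi(x) \not\subset \ker \eta(y)$ for all distinct $x,y \in \Lambda$.
\end{definition}

If $\Gamma$ is transverse, then $\xi$ is injective and~\eqref{eq:limits} implies that $\gamma_n z \rightarrow x$, locally uniformly for $z \in \Lambda \setminus \{y\}$. So $\Gamma$ acts on $\Lambda$ as a convergence group.

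We use the following facts about a projective Anosov representation $\rho$ of an infinite group $\Gamma$, see~\cite{GW,KLP,BPS}. The group $\Gamma$ is word hyperbolic, $\ker \rho$ is finite, and $\rho(\Gamma)$ is transverse with limit set equivariantly homeomorphic to $\partial \Gamma$. If $\gamma$ has infinite order and fixed points $\gamma^\pm$, then $\rho(\gamma)$ is proximal with attracting line $\xi(\gamma^+)$ and repelling hyperplane $\ker\eta(\gamma^-)$.

A transverse group is \emph{relatively projective Anosov} if it is relatively hyperbolic and $\Lambda$ is equivariantly homeomorphic to its Bowditch boundary.

\subsection{Invariant domains}

\begin{observation}\label{obs:necessary}
If a transverse group preserves a properly convex domain $\Omega$, then $\xi(\Lambda) \subset \overline{\Omega}$. In particular, $\xi : \Lambda \rightarrow \Pb(\Rb^d)$ is null-homotopic.
\end{observation}

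\begin{proof}
Apply~\eqref{eq:limits} to a point of $\Omega$ outside $\Pb(\ker\eta(y))$.
\end{proof}

\begin{observation}\label{obs:sufficient}
Suppose $H \leq \GL_d(\Rb)$, $f_0 \in \Rb^{d*}$, and $c>0$. Each of the following implies that $H$ preserves a properly convex domain in $\Pb(\Rb^d)$:
\begin{enumerate}
\item $f_0(hw) \geq c\norm{hw}$ for all $h \in H$ and all $w$ in some non-empty open set $W \subset \Rb^d \setminus \{0\}$,
\item there is $v_0 \in \Rb^d$ with $f_0(hv_0) \geq c\norm{h}$ for all $h \in H$.
\end{enumerate}
\end{observation}

\begin{proof}
In case (1), the positive linear combinations of elements of $HW$ form an open invariant convex cone. It lies in $\{v : f_0(v) \geq c\norm{v}\}$, so it is properly convex. In case (2), $f_0(hw) \geq \frac{c}{2}\norm{h}$ for $w$ in a small ball around $v_0$, and so (1) holds with a different constant.
\end{proof}

\section{Constructing an invariant convex domain}\label{sec:domain}

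In this section we prove Theorem~\ref{thm:transverse}. As in~\cite[Section 3]{Z}, the idea is to lift the maps $\xi$ and $\eta$. We read off the signs of $\eta$ from the dynamics, so cut points of $\Lambda$ cause no difficulty.

\begin{lemma}\label{lem:lift}
Suppose $\Gamma$ is transverse, $\Lambda$ is connected and is not a point, and $\xi$ has a continuous lift $\wt{\xi}$ to the unit sphere. Then $\Gamma$ preserves a properly convex domain.
\end{lemma}

\begin{proof}
The preimage of $\xi(\Lambda)$ in $\Rb^d \setminus \{0\}$ has two components, $\pm \Rb_{>0}\wt{\xi}(\Lambda)$. For $\gamma \in \Gamma$ let $\wt{\gamma} \in \SL^\pm_d(\Rb)$ be the representative which preserves each of them. This defines a lift of $\Gamma$.

Suppose $\gamma_n \rightarrow x$ and $\gamma_n^{-1} \rightarrow y$. Along a subsequence, $\wt{\gamma}_n/\norm{\wt{\gamma}_n} \rightarrow \wt{\xi}(x) \otimes f$ for a unit representative $f$ of $\eta(y)$. If $z \neq y$, then $f(\wt{\xi}(z)) \neq 0$. Further, $\wt{\gamma}_n \wt{\xi}(z)$ is a positive multiple of $\wt{\xi}(\gamma_n z)$, which converges to $\wt{\xi}(x)$. Hence $f(\wt{\xi}(z))>0$.

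Every $y \in \Lambda$ arises in this way. So $\eta(y)$ has a unique unit representative $\wt{\eta}(y)$ which is positive on $\wt{\xi}(\Lambda \setminus \{y\})$. Moreover, every limit of $\wt{\gamma}/\norm{\wt{\gamma}}$ along distinct elements has the form $\wt{\xi}(x) \otimes \wt{\eta}(y)$.

Now fix distinct $x_1,x_2 \in \Lambda$ and let
\begin{align*}
v_0 = \wt{\xi}(x_1)+\wt{\xi}(x_2), \qquad f_0 = \wt{\eta}(x_1)+\wt{\eta}(x_2).
\end{align*}
Then $f_0(\wt{\xi}(x))>0$ and $\wt{\eta}(x)(v_0)>0$ for all $x \in \Lambda$. So the numbers $f_0(\wt{\gamma}v_0)/\norm{\wt{\gamma}}$ are positive, and so are all their limits along distinct elements. Thus Observation~\ref{obs:sufficient} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
\textbf{Case 1:} Suppose $\Lambda$ is connected and is neither a point nor a circle. A compact connected metric space with more than one point, which is disconnected by the removal of any two points, is a circle~\cite[Chapter IV, Theorem 12.1]{N}. So, following Zimmer, we can choose $y \neq z$ with $\Lambda \setminus \{y,z\}$ connected.

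Let $f_y,f_z$ represent $\eta(y),\eta(z)$. The function $f_y/f_z$ has constant sign on $\xi(\Lambda \setminus \{y,z\})$, and we may assume that it is positive. Then $f_y+f_z$ does not vanish on this set. By transversality it does not vanish at $\xi(y)$ or $\xi(z)$ either. So $\xi(\Lambda)$ lies in an affine chart, $\xi$ lifts, and Lemma~\ref{lem:lift} applies. \medskip

\noindent\textbf{Case 2:} Suppose $\Gamma$ is one-ended, with finite generating set $\Sigma$, and is not virtually a closed hyperbolic surface group.

We first show that $\Lambda$ is connected. If not, write it as a union of two disjoint non-empty compact sets and choose neighborhoods $N_1,N_2$ of them with disjoint closures. The distance between $F(\gamma)$ and $F(\gamma s)$ tends to zero for each $s \in \Sigma$. So the sets $F^{-1}(N_1)$ and $F^{-1}(N_2)$ are infinite, cover all but finitely many elements, and are joined by finitely many edges of the Cayley graph. This contradicts one-endedness.

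If $\Lambda$ were a circle, then a torsion-free finite index subgroup of $\Gamma$ would be isomorphic to a Fuchsian group~\cite{T88,G,CJ}. Being finitely generated and one-ended, it would be a closed hyperbolic surface group. So by Case 1 we may assume that $\Lambda$ is a single point $([u],[h])$, where $\norm{u}=\norm{h}=1$.

Lift $\Gamma$ by requiring $\wt{\gamma}u \in \Rb_{>0}u$. By~\eqref{eq:limits} there are signs $\epsilon(\gamma)$ such that
\begin{align*}
\wt{\gamma}/\norm{\wt{\gamma}} - \epsilon(\gamma)\, u \otimes h \rightarrow 0
\end{align*}
as $\gamma$ leaves every finite set. Multiplying on the left by $\wt{s}$ shows that $\epsilon(s\gamma)=\epsilon(\gamma)$ for $s \in \Sigma$ and all but finitely many $\gamma$. Since $\Gamma$ is one-ended, $\epsilon$ is constant outside a finite set. After changing the sign of $h$ if necessary, this constant is $1$.

Choose $f_0$ and $v$ with $f_0(u)>0$ and $h(v)>0$. Then $f_0(\wt{\gamma}v) \geq c\norm{\wt{\gamma}}$ outside a finite set for some $c>0$, while $f_0(\wt{\gamma}u)>0$ for all $\gamma$. So Observation~\ref{obs:sufficient} applies to $v_0 = v+tu$ when $t$ is large.
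\end{proof}

\section{Surface groups}

\begin{proposition}\label{prop:surface}
Suppose $\Gamma \leq \PGL_2(\Rb)$ is a cocompact lattice. Then the following are equivalent:
\begin{enumerate}
\item some projective Anosov representation $\Gamma \rightarrow \PGL_d(\Rb)$ preserves no properly convex domain,
\item $d$ is even or $\Gamma$ lifts to $\SL_2^\pm(\Rb)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $d$ is even. The representation on $\operatorname{Sym}^{d-1}\Rb^2$ is projective Anosov, with boundary map $[u] \mapsto [u^{d-1}]$. Since $(-u)^{d-1} = -u^{d-1}$, this loop is not null-homotopic. Suppose instead that $\Gamma$ lifts. Then $\gamma \mapsto [\wt{\gamma} \oplus I_{d-2}]$ is projective Anosov and its boundary map parametrizes a projective line. In both cases (1) follows from Observation~\ref{obs:necessary}.

Conversely, suppose $\rho$ is as in (1) and $d$ is odd. Then $\PGL_d(\Rb) \cong \SL_d(\Rb)$, so $\Gamma$ acts on the unit sphere of $\Rb^d$. By Lemma~\ref{lem:lift}, $\xi$ does not lift. So the preimage of $\xi(\Lambda)$ in the sphere is a connected double cover of $\Lambda \cong \Pb(\Rb^2)$, and the action of $\Gamma$ on it covers the standard action on $\Pb(\Rb^2)$.

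Identify this cover with the unit circle of $\Rb^2$. The two homeomorphisms of the circle which cover a given $\gamma \in \PGL_2(\Rb)$ are induced by its two representatives in $\SL^\pm_2(\Rb)$. So the action defines a lift of $\Gamma$.
\end{proof}

\begin{remark}
A rotation of order two has only representatives of order four. So if $\Gamma$ contains one and $d$ is odd, then every projective Anosov representation $\Gamma \rightarrow \PGL_d(\Rb)$ is strongly convex cocompact. For triangle reflection groups and $d=3$, compare~\cite{LLS}.
\end{remark}

The next lemma is classical.

\begin{lemma}\label{lem:parity}
Suppose $\Gamma \leq \PGL_2(\Rb)$ is a torsion-free cocompact lattice and $S = \Gamma \backslash \Hb^2$. Then $\Gamma$ lifts to $\SL_2^\pm(\Rb)$ if and only if $\chi(S)$ is even.
\end{lemma}

\begin{proof}
The unit tangent bundle of $S$ is $T^1S = \Gamma \backslash (\Hb^2 \times \Pb(\Rb^2))$. As above, a lift of $\Gamma$ is the same as a lift of its action to the connected double cover of $\Hb^2 \times \Pb(\Rb^2)$. This exists exactly when $T^1S$ has a double cover which is connected over the fibers, that is, when some class in $H^1(T^1S;\Zb/2)$ is non-zero on a fiber. By the Gysin sequence
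\begin{align*}
H^1(T^1S;\Zb/2) \longrightarrow H^0(S;\Zb/2) \xrightarrow{\ w_2(S)\ } H^2(S;\Zb/2),
\end{align*}
such a class exists exactly when $w_2(S)=0$. Finally, $w_2(S)$ evaluates to $\chi(S)$ modulo two.
\end{proof}

\section{Free products}

In this section we combine two Anosov groups by a ping-pong argument which depends on a sign. One sign produces an invariant domain and the other rules it out. Combination theorems for Anosov groups were proved by Dey and Kapovich~\cite{DK}. Danciger, Gu\'eritaud, and Kassel~\cite{DGK3} proved a free product theorem for convex cocompact groups, which could replace the positive sign in our application.

\begin{definition}
An infinite, torsion-free, finitely generated group $A \leq \SL_d^\pm(\Rb)$ is \emph{admissible} if $A \rightarrow \PGL_d(\Rb)$ is projective Anosov and there is $c>0$ such that
\begin{align}\label{eq:admissible}
e_d^*(ae_1) \geq 2c\norm{a} \quad \text{for all } a \in A \setminus \{1\}.
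\end{align}
\end{definition}

\begin{lemma}\label{lem:admissible}
Suppose $A \leq \PGL_d(\Rb)$ is torsion-free and strongly convex cocompact, with strictly convex domain $\Omega$ and limit set $\Lambda$. Then $\Pb(\ker\eta(x))$ supports $\Omega$ at $\xi(x) \in \partial\Omega$ for every $x \in \Lambda$. If $\xi(\Lambda) \neq \partial\Omega$, then $A$ is isomorphic to an admissible group.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:DGK}, $A$ is projective Anosov. Let $\wh{\Omega}$ be one of the two closed cones over $\overline{\Omega}$, and identify $A$ with its lift preserving $\wh{\Omega}$.

Let $T$ be a limit of $a/\norm{a}$ along distinct elements. Then $T\wh{\Omega} \subset \wh{\Omega}$. So by~\eqref{eq:limits} we can write $T = u \otimes h$, where $u \in \wh{\Omega}$ represents some $\xi(x)$, and $h$ represents some $\eta(y)$ and is non-negative on $\wh{\Omega}$. Every point of $\Lambda$ occurs both as $x$ and as $y$. Since $\xi(y) \subset \ker\eta(y)$, the first assertion follows.

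Now choose a unit vector $v \in \wh{\Omega}$ with $[v] \in \partial\Omega \setminus \xi(\Lambda)$. Let $f$ be a unit functional which is non-negative on $\wh{\Omega}$ and vanishes at $v$. By strict convexity, a supporting hyperplane meets $\overline{\Omega}$ in only one point. So $f(Tv) = f(u)h(v)>0$ for every $T$ as above. Hence $f(av)/\norm{a}$ has a positive lower bound outside a finite subset of $A$.

In particular the stabilizer of $[v]$ is finite, hence trivial. By strict convexity again, $f(av)>0$ for all $a \neq 1$. Finally, conjugate by an orthogonal matrix taking $(v,f)$ to $(e_1,e_d^*)$.
\end{proof}

\begin{proposition}\label{prop:combination}
Suppose $A$ and $B$ are admissible. Then there are projective Anosov representations $\rho_{+}, \rho_{-} : A * B \rightarrow \PGL_d(\Rb)$ such that $\rho_+$ preserves a properly convex domain and $\rho_-$ does not.
\end{proposition}

For the rest of the section fix $c \in (0,1/2]$ satisfying~\eqref{eq:admissible} for both groups. Also fix a sign $\epsilon = \pm 1$ and a number $t>1$, which will be taken large. Define $g \in \SL_d^\pm(\Rb)$ by
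\begin{align*}
ge_d = te_1, \qquad ge_1 = \epsilon t^{-1}e_d, \qquad ge_j = e_j \text{ for } 1<j<d.
\end{align*}
The singular values of $g$ and of $g^{-1}$ are $t,1,\dots,1,t^{-1}$. Further,
\begin{align}\label{eq:g}
\norm{g - t\, e_1 \otimes e_d^*} \leq 1 \quad \text{and} \quad \norm{\epsilon g^{-1} - t\, e_1 \otimes e_d^*} \leq 1.
\end{align}
Define $\rho : A*B \rightarrow \SL_d^\pm(\Rb)$ by $\rho(a)=a$ on $A$ and $\rho(b) = gbg^{-1}$ on $B$.

A \emph{letter} is a non-trivial element of one of the two factors. For letters $a \in A$ and $b \in B$ let
\begin{align*}
L_a = \epsilon g^{-1}a \quad \text{and} \quad L_b = gb.
\end{align*}
If $\gamma = s_1 \cdots s_m$ is a reduced word, then
\begin{align}\label{eq:word}
\rho(\gamma) = \pm g^{i} L_{s_1} \cdots L_{s_m} g^{-j}.
\end{align}
Here $i=1$ if $s_1 \in A$, $j=1$ if $s_m \in B$, and otherwise these exponents are zero. The sign is positive when $\epsilon=1$.

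Finally, let $r=c/8$ and consider the open properly convex cone
\begin{align*}
U = \left\{ u \neq 0 : \norm{u/\norm{u} - e_1} < r \right\}.
\end{align*}
By~\eqref{eq:admissible}, for every letter $s$ and every $u \in U$,
\begin{align}\label{eq:positive}
e_d^*(su) \geq c\norm{s}\norm{u}.
\end{align}

\begin{lemma}\label{lem:anosov}
With the notation above, if $t$ is large, then $L_sU \subset U$ for every letter $s$ and $\rho$ is projective Anosov.
\end{lemma}

\begin{proof}
Let $u \in U$. By~\eqref{eq:g} and~\eqref{eq:positive}, $L_su = \lambda e_1+w$ where $\lambda \geq ct\norm{s}\norm{u}$ and $\norm{w} \leq \norm{s}\norm{u}$. So if $t$ is large in terms of $c$, then
\begin{align*}
L_su \in U \quad \text{and} \quad \norm{L_su} \geq \frac{ct}{2}\norm{s}\norm{u}.
\end{align*}
Also $\norm{\wedge^2L_s} \leq t\,\sigma_1(s)\sigma_2(s)$. So for $L = L_{s_1}\cdots L_{s_m}$ we have
\begin{align*}
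\frac{\sigma_1}{\sigma_2}(L) = \frac{\norm{L}^2}{\norm{\wedge^2L}} \geq \prod_{k=1}^m \frac{c^2t}{4}\, \frac{\sigma_1}{\sigma_2}(s_k).
\end{align*}
Let $C,\kappa$ be Anosov constants for both $A$ and $B$, and take $t \geq 4C/c^2$. Then the product is at least $e^{\kappa\sum\abs{s_k}}$. For the union of the generating sets of $A$ and $B$, a reduced word $\gamma = s_1\cdots s_m$ has length $\sum\abs{s_k}$. So~\eqref{eq:word} gives $\frac{\sigma_1}{\sigma_2}(\rho(\gamma)) \geq t^{-4}e^{\kappa\abs{\gamma}}$.
\end{proof}

\begin{lemma}
With the notation above, if $\epsilon=1$ and $t$ is large, then $\rho$ preserves a properly convex domain.
\end{lemma}

\begin{proof}
The set $W = \{u \in U : e_d^*(u) > \frac{r}{2}\norm{u}\}$ is open and non-empty. By~\eqref{eq:g}, $g^{-1}W \subset U$ when $t$ is large. So by~\eqref{eq:word} and Lemma~\ref{lem:anosov}, the set $\rho(\gamma)W$ lies in $U$ if $\gamma=1$ or $s_1 \in B$, and it lies in $s_1U$ if $s_1 \in A$.

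Let $f_0 = e_d^*+\frac{c}{2}e_1^*$. For $w \in U$ we have
\begin{align*}
f_0(w) \geq \left(\frac{c}{2}-2r\right)\norm{w} = \frac{c}{4}\norm{w}.
\end{align*}
For $w \in s_1U$, Equation~\eqref{eq:positive} gives $e_d^*(w) \geq c\norm{w}$, and hence $f_0(w) \geq \frac{c}{2}\norm{w}$. So Observation~\ref{obs:sufficient} applies.
\end{proof}

\begin{lemma}
With the notation above, if $\epsilon=-1$ and $t$ is large, then $\rho$ preserves no properly convex domain.
\end{lemma}

\begin{proof}
Suppose a proximal matrix $T$ maps a non-empty open properly convex cone into itself. Then its top eigenvalue $\lambda$ is positive. Indeed, $T^nu/\lambda^n$ has a non-zero limit $w$ for some $u$ in the cone, and if $\lambda<0$, then both $w$ and $-w$ lie in the closure of the cone.

Fix letters $a \in A$ and $b \in B$. Since the groups are torsion-free, $a^2$ and $b^2$ are letters. By Lemma~\ref{lem:anosov}, the matrix
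\begin{align*}
T = \rho(b^2a^2) = -L_{b^2}L_{a^2}
\end{align*}
is proximal and $-T$ maps $U$ into itself. So the top eigenvalue of $T$ is negative.

If $\rho$ preserved a properly convex domain, then $\rho(a)$ and $\rho(b)$ would permute the two cones over it. Then $T$ would preserve each cone, so its top eigenvalue would be positive. This is a contradiction.
\end{proof}

These three lemmas prove Proposition~\ref{prop:combination}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $\Gamma$ be as in the theorem. Fix a projective Anosov representation $\rho : \Gamma \rightarrow \PGL_d(\Rb)$, with limit set $\Lambda \cong \partial\Gamma$. Anosov representations of torsion-free groups are faithful. By Stallings' theorem~\cite{St}, $\partial\Gamma$ is disconnected exactly when $\Gamma$ is a non-trivial free product. By~\cite{T88,G,CJ}, it is a circle exactly when $\Gamma$ is a closed hyperbolic surface group. \medskip

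\noindent\textbf{Case 1:} $\partial\Gamma$ is connected and is not a circle. Then every projective Anosov representation is strongly convex cocompact by Theorems~\ref{thm:transverse} and~\ref{thm:DGK}. This is the case covered by Theorem~\ref{thm:Z}. \medskip

\noindent\textbf{Case 2:} $\Gamma = \pi_1(S)$. A hyperbolic structure on $S$ and a totally geodesic plane in $\Hb^{d-1}$ give a convex cocompact representation into $\PO(1,d-1)$. This proves (1). Part (2) follows from Proposition~\ref{prop:surface}, Lemma~\ref{lem:parity}, and Theorem~\ref{thm:DGK}. \medskip

\noindent\textbf{Case 3:} $\Gamma$ is a non-trivial free product. By the theorems of Grushko and Stallings, $\Gamma = \Gamma_1 * \dots * \Gamma_k$ where $k \geq 2$ and each factor is infinite cyclic or one-ended. The next lemma adapts an argument of Canary and Tsouvalas~\cite[Section 4]{CT}.

\begin{lemma}
With the notation above, each $\Gamma_i$ is isomorphic to an admissible group.
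\end{lemma}

\begin{proof}
If $\Gamma_i$ is cyclic, apply Lemma~\ref{lem:admissible} to the group generated by a hyperbolic translation in $\PO(1,d-1)$.

Suppose $\Gamma_i$ is one-ended. Free factors are undistorted, so $\rho|_{\Gamma_i}$ is projective Anosov. Its limit set $\Lambda_i \subset \Lambda$ is infinite and connected. Since $\Lambda$ is disconnected, there is some $z \in \Lambda \setminus \Lambda_i$. By transversality $\xi(\Lambda_i)$ misses the hyperplane $\Pb(\ker\eta(z))$, and so $\xi|_{\Lambda_i}$ lifts. By Lemma~\ref{lem:lift} and Theorem~\ref{thm:DGK}, $\rho(\Gamma_i)$ is strongly convex cocompact. Let $\Omega$ be an associated strictly convex domain with $C^1$ boundary.

By Lemma~\ref{lem:admissible}, it remains to show that $\xi(\Lambda_i) \neq \partial\Omega$. Suppose equality holds. Since $\partial\Omega$ is $C^1$, the hyperplanes $\Pb(\ker\eta(x))$ with $x \in \Lambda_i$ are then all the supporting hyperplanes of $\Omega$. As $d \geq 3$, they cover $\Pb(\Rb^d) \setminus \Omega$. So $\xi(z) \in \Omega$ by transversality. But then $\Pb(\ker\eta(z))$ contains a projective line through a point of $\Omega$. This line meets $\partial\Omega = \xi(\Lambda_i)$, which contradicts transversality.
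\end{proof}

Now suppose $j<k$ and $\Gamma_1 * \dots * \Gamma_j$ is isomorphic to an admissible group. By Proposition~\ref{prop:combination} and Theorem~\ref{thm:DGK}, the group $\Gamma_1 * \dots * \Gamma_{j+1}$ has a strongly convex cocompact representation $\rho_+$. Its limit set is disconnected, while the boundary of the associated domain is connected. So by Lemma~\ref{lem:admissible}, this group is again isomorphic to an admissible group.

By induction, Proposition~\ref{prop:combination} applies to the pair $\Gamma_1 * \dots * \Gamma_{k-1}$ and $\Gamma_k$. The resulting $\rho_+$ proves (1), and the resulting $\rho_-$ proves (2). \qed

\section{Entropy rigidity}\label{sec:entropy}

In this section $n=d-1 \geq 2$ is the dimension of $\Omega$. As in~\cite{BMZ,Z}, we pass from the Hilbert metric to the Blaschke metric. As in Ledrappier-Wang~\cite{LW} and Liu~\cite{Liu}, we then look for a Busemann function with constant Laplacian $n-1$. In place of their averaging arguments we use the weighted estimate~\eqref{eq:mass}, for which divergence of the Poincar\'e series is enough.

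\subsection{The Riemannian setting}

\begin{proposition}\label{prop:riemannian}
Suppose $(X,h)$ is a complete connected Riemannian $n$-manifold with $\Ric \geq -(n-1)$, $\Gamma$ acts properly discontinuously on $X$ by isometries, and
\begin{align*}
\sum_{\gamma \in \Gamma} e^{-(n-1)d_h(o,\gamma o)} = \infty.
\end{align*}
Then $X$ has a smooth unit vector field $Z$ such that $\Ric(Z,Z)=-(n-1)$ and $\nabla_YZ = Y-h(Y,Z)Z$ for all $Y$.
\end{proposition}

\begin{proof}
Let $r = d_h(o,\cdot)$ and let $B_R$ be the ball of radius $R$ around $o$. By the Laplacian comparison theorem,
\begin{align*}
\mu = (n-1)\coth(r)\,dV - \Delta r
\end{align*}
is a non-negative distribution on $X \setminus \{o\}$, and hence a Radon measure. By approximation, every compactly supported Lipschitz function $\varphi$ on $X \setminus \{o\}$ satisfies
\begin{align*}
\int \varphi\, d\mu = \int \Big( (n-1)\coth(r)\varphi + h(\nabla\varphi,\nabla r) \Big) dV.
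\end{align*}
For $T>2$ let $\psi$ be the function which vanishes outside $[1,T+1]$, equals $1$ on $[2,T]$, and is affine on $[1,2]$ and on $[T,T+1]$. Take $\varphi = \psi(r)\sinh^{1-n}(r)$. Since $\abs{\nabla r}=1$ almost everywhere, the terms containing $\coth(r)$ cancel and
\begin{align*}
\int \varphi\, d\mu = \int \psi'(r)\sinh^{1-n}(r)\, dV \leq \int_{\{1 \leq r \leq 2\}} \sinh^{1-n}(r)\, dV.
\end{align*}
Letting $T \rightarrow \infty$ gives
\begin{align}\label{eq:mass}
\int_{\{r \geq 2\}} e^{-(n-1)r}\, d\mu < \infty.
\end{align}

Fix $R$. Each point of $X$ lies in at most $\#\{\gamma : r(\gamma o) \leq 2R\}$ of the balls $\gamma B_R$. Also $r \leq r(\gamma o)+R$ on $\gamma B_R$. So~\eqref{eq:mass} implies that
\begin{align*}
\sum_{r(\gamma o) \geq R+2} e^{-(n-1)r(\gamma o)}\mu(\gamma B_R) < \infty.
\end{align*}
The same series without the factors $\mu(\gamma B_R)$ diverges. Hence for every $k \geq 1$ there is $\gamma_k \in \Gamma$ with
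\begin{align*}
r(\gamma_ko) \geq 2k+2 \quad \text{and} \quad \mu(\gamma_kB_k) < 1/k.
\end{align*}

The functions $b_k = r\circ\gamma_k - r(\gamma_ko)$ are $1$-Lipschitz and vanish at $o$. So a subsequence converges locally uniformly to a $1$-Lipschitz function $b$. On $B_k$ we have
\begin{align*}
\Delta b_k = (n-1)\coth(r\circ\gamma_k)\,dV - \gamma_k^*\mu.
\end{align*}
Thus $\Delta b = n-1$ as distributions, and $b$ is smooth by elliptic regularity.

Given $x \in X$, the function $b_k$ decreases at unit speed along a minimizing geodesic from $x$ to $\gamma_k^{-1}o$. Passing to a limit, $b$ decreases at unit speed along some ray starting at $x$. So $Z = \nabla b$ is a unit vector field, and Bochner's formula reads
\begin{align*}
0 = \abs{\nabla^2b}^2 + \Ric(Z,Z).
\end{align*}
The Hessian $\nabla^2b$ annihilates $Z$ and has trace $n-1$. So $\abs{\nabla^2b}^2 \geq n-1$, with equality only if it is the identity on $Z^\perp$. Since $\Ric(Z,Z) \geq -(n-1)$, both inequalities are equalities.
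\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}

The hyperbolic affine sphere over $\Omega$ induces a complete $\Aut(\Omega)$-invariant Riemannian metric $h$ on $\Omega$, the \emph{Blaschke metric}, and a symmetric $3$-tensor $K$, the \emph{Pick form}, see~\cite{CY,Lof}. Let $\nabla$ be the Levi-Civita connection of $h$. We use the following facts.
\begin{enumerate}
\item The Gauss and Codazzi equations~\cite[Chapter II]{NS}: $\nabla K$ is a symmetric $4$-tensor and, with $K$ suitably normalized,
\begin{align*}
\Ric(Y,Y) = -(n-1)h(Y,Y) + \abs{K(Y,\cdot,\cdot)}^2.
\end{align*}
\item Calabi's estimate $\Ric \leq 0$~\cite{Cal}. In particular, $\abs{K}$ is bounded.
\item The Pick-Berwald theorem~\cite[Chapter II]{NS}: if $K \equiv 0$, then the affine sphere is a quadric, and so $\Omega$ is an ellipsoid.
\item Tholozan's inequality $d_h < d_\Omega+1$~\cite{Tho}.
\end{enumerate}

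Suppose $Q_\Gamma(n-1)=\infty$. By (1) and (4), Proposition~\ref{prop:riemannian} applies to $(\Omega,h)$ and provides a vector field $Z$. Then (1) gives $K(Z,\cdot,\cdot)=0$. Differentiating this identity and using the symmetry of $\nabla K$,
\begin{align*}
(\nabla_ZK)(Y,\cdot,\cdot) = (\nabla_YK)(Z,\cdot,\cdot) = -K(\nabla_YZ,\cdot,\cdot) = -K(Y,\cdot,\cdot).
\end{align*}
So $Z\abs{K}^2 = -2\abs{K}^2$. The flow of $Z$ is complete, so $\abs{K}$ grows exponentially along the backward orbit of any point where $K \neq 0$. By (2) there is no such point. Then $\Omega$ is an ellipsoid by (3). \qed

\subsection{Proof of Corollary~\ref{cor:entropy}}

The difference between $d_\Omega(o,\gamma o)$ and $\frac{1}{2}\log\frac{\sigma_1}{\sigma_d}(\gamma)$ is bounded on $\Aut(\Omega)$~\cite[Proposition 10.1]{DGK2}. In particular, $\delta_\Gamma$ does not depend on the invariant domain, and lattices in $\PO(1,d-1)$ have $\delta_\Gamma=d-2$.

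Conversely, suppose $\delta_\Gamma=d-2$. We claim that $Q_\Gamma(\delta_\Gamma)=\infty$. In case (2) this is a theorem of Canary, Zhang, and Zimmer~\cite{CZZ}: for a relatively projective Anosov group, the Poincar\'e series of $\frac{1}{2}\log\frac{\sigma_1}{\sigma_d}$ diverges at its critical exponent whenever that exponent is finite.

In case (1) we use a standard counting argument. Take $o$ in the convex set, and choose $D$ so that every point of the set is within distance $D$ of $\Gamma o$. Let $N(r) = \#\{\gamma : d_\Omega(o,\gamma o) \leq r\}$. Subdividing the segment $[o,\gamma o]$ shows that
\begin{align*}
N(r+s) \leq N(r+D)N(s+D).
\end{align*}
So $r \mapsto N(r+2D)$ is submultiplicative, and hence $N(r+2D) \geq e^{\delta_\Gamma r}$ for all $r>0$. Then
\begin{align*}
Q_\Gamma(\delta_\Gamma) = \delta_\Gamma\int_0^\infty N(r)e^{-\delta_\Gamma r}dr = \infty.
\end{align*}

By Theorem~\ref{thm:entropy}, $\Omega$ is an ellipsoid. So we can assume that $\Gamma \leq \PO(1,d-1)$. In case (1), $\Gamma$ is convex cocompact in the classical sense. In case (2), all its limit points are conical or bounded parabolic. Either way, $\Gamma$ is geometrically finite~\cite{Bow}. Finally, a geometrically finite subgroup of $\PO(1,d-1)$ with critical exponent $d-2$ is a lattice~\cite{Sul,T84}. \qed

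\section{Regularity rigidity}\label{sec:regularity}

As in~\cite[Section 8]{Z}, we study the map which sends a point of the limit set to its tangent space. We show that the graph of this map is the limit set in a larger flag manifold, and then we differentiate a second time.

\subsection{Some notation}

Let $G$ and $\Gamma$ be as in Theorem~\ref{thm:flag}. Fix a minimal parabolic subgroup $P_0=MAN$, with simple restricted roots $\Pi$ and root spaces $\gf_\alpha$. The subgroups containing $P_0$ are the standard parabolic subgroups $P_\theta$ with $\theta \subset \Pi$. Their Lie algebras $\pf_\theta$ are exactly the subalgebras containing the Lie algebra of $P_0$. We index them so that, for a positive root $\alpha$, we have $\gf_{-\alpha} \subset \pf_\theta$ exactly when no element of $\theta$ occurs in $\alpha$. So $P_\Pi=P_0$ and $P_\emptyset=G$.

An element of $G$ is \emph{loxodromic} if it is conjugate to some $ma$, where $m \in M$ and $a \in A$ lies in the open positive chamber. It has an attracting fixed point in $G/P_0$, whose basin is the complement of a proper Zariski closed subset.

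By~\cite{B97,BQ}, $\Gamma$ contains loxodromic elements, and the closure $\Lambda_\Pi$ of the set of their attracting fixed points is the unique minimal closed invariant subset of $G/P_0$. The \emph{limit set} $\Lambda_\theta$ is its image in $G/P_\theta$. Since $\Gamma$ is Zariski dense, so is $\Lambda_\theta$. In particular, $\Lambda_\theta$ is infinite when $\theta \neq \emptyset$.

\subsection{Tangent spaces of limit sets}

\begin{lemma}\label{lem:algebraic}
Suppose $W$ is a finite dimensional algebraic representation of $G$ and $\Psi : \Lambda_\Pi \rightarrow \Pb(W)$ is continuous and $\Gamma$-equivariant. Then there is a point $w_0 \in \Pb(W)$, fixed by $P_0$, such that $\Psi(gP_0)=gw_0$ whenever $gP_0 \in \Lambda_\Pi$.
\end{lemma}

\begin{proof}
The span of $\Psi(\Lambda_\Pi)$ is invariant under $\Gamma$, hence under $G$. So we can assume that it equals $W$. After conjugating, we can also assume that $\Gamma$ contains an element $\gamma=ma$ as above. Its attracting fixed point is $x^+=P_0$.

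Let $O$ be the intersection of $\Lambda_\Pi$ with the basin of $x^+$. Then $O$ is dense in $\Lambda_\Pi$. Otherwise, by minimality and compactness, finitely many translates of the complement of the basin would cover the Zariski dense set $\Lambda_\Pi$. So $\Psi(O)$ spans $W$.

Let $\lambda$ be the largest eigenvalue of $a$ on $W$, and let $\pi$ be the spectral projection onto its eigenspace. Since $M$ is compact, there are $n_k \rightarrow \infty$ with $m^{n_k} \rightarrow 1$. Then $\lambda^{-n_k}\gamma^{n_k} \rightarrow \pi$. For $y \in O$ we have $\gamma^{n_k}\Psi(y) \rightarrow \Psi(x^+)$, so $\pi$ maps the line $\Psi(y)$ into the line $w_0=\Psi(x^+)$. These lines span $W$, so $w_0$ is the whole top eigenspace of $a$. It is therefore invariant under $MAN$.

Finally, the continuous equivariant maps $\Psi$ and $gP_0 \mapsto gw_0$ agree at $x^+$, whose orbit is dense in $\Lambda_\Pi$.
\end{proof}

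Suppose that $\Lambda_\theta$ is a $C^1$ submanifold. By minimality, all its components have the same dimension. For $x \in \Lambda_\theta$ define
\begin{align*}
\tf(x) = \left\{ X \in \gf : \tfrac{d}{ds}\big|_{s=0}\exp(sX)x \in T_x\Lambda_\theta \right\}.
\end{align*}
This gives a continuous $\Gamma$-equivariant map from $\Lambda_\theta$ to a Grassmannian $\Gr(\gf)$. It is $C^1$ when $\Lambda_\theta$ is $C^2$.

\begin{lemma}\label{lem:tangent}
If $\Lambda_\theta$ is a $C^1$ submanifold, then there is a $P_0$-invariant subspace $\tf_\theta \supset \pf_\theta$ of $\gf$ such that:
\begin{enumerate}
\item $\tf(gP_\theta) = \Ad(g)\tf_\theta$ whenever $gP_0 \in \Lambda_\Pi$,
\item $\tf_\theta \not\subset \pf_{\theta_1}$ for every non-empty $\theta_1 \subset \theta$,
\item $\tf_\theta \cap \gf_{-\beta} \neq 0$ for every $\beta \in \theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspace $\tf_\theta$ and part (1) come from Lemma~\ref{lem:algebraic} and the Pl\"ucker embedding.

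If $\tf_\theta \subset \pf_{\theta_1}$, then by (1) the projection $\Lambda_\theta \rightarrow G/P_{\theta_1}$ has zero derivative everywhere. Since $\Lambda_\theta$ is a compact manifold, the image $\Lambda_{\theta_1}$ is finite. This proves (2).

Now fix $\beta \in \theta$. Since $\tf_\theta$ is $A$-invariant, it is the sum of its intersections with the weight spaces of $A$. So by (2) there is a positive root $\alpha$ in which $\beta$ occurs and a non-zero $X \in \tf_\theta \cap \gf_{-\alpha}$. Choose such an $\alpha$ of minimal height, and suppose for a contradiction that $\alpha \neq \beta$.

The simple root spaces generate the Lie algebra of $N$. So $\gf_\alpha$ is spanned by brackets $[Y_1,Y_2]$, where $Y_i \in \gf_{\alpha_i}$ and $\alpha_1,\alpha_2$ are positive roots with sum $\alpha$. The Killing form $\mathcal{B}$ pairs $\gf_{-\alpha}$ and $\gf_\alpha$ perfectly, so for one such bracket
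\begin{align*}
\mathcal{B}([X,Y_1],Y_2) = \mathcal{B}(X,[Y_1,Y_2]) \neq 0.
\end{align*}
After relabeling, $\beta$ occurs in $\alpha_2$. Since $\tf_\theta$ is $N$-invariant, $[X,Y_1]$ is then a non-zero element of $\tf_\theta \cap \gf_{-\alpha_2}$. This contradicts the choice of $\alpha$.
\end{proof}

\begin{lemma}\label{lem:invariant}
If $\Lambda_\theta$ is a $C^2$ submanifold, then $\tf_\theta$ is $P_\theta$-invariant.
\end{lemma}

\begin{proof}
The stabilizer of $\tf_\theta$ in $P_\theta$ contains $P_0$, so it equals $P_{\theta'}$ for some $\theta' \supset \theta$. The map
\begin{align*}
gP_{\theta'} \mapsto (gP_\theta, \Ad(g)\tf_\theta)
\end{align*}
is a smooth embedding of $G/P_{\theta'}$ into $G/P_\theta \times \Gr(\gf)$. By Lemma~\ref{lem:tangent}(1), it sends $\Lambda_{\theta'}$ onto the graph of the $C^1$ map $x \mapsto \tf(x)$. So $\Lambda_{\theta'}$ is a $C^1$ submanifold, and Lemma~\ref{lem:tangent} applies to it. The projection of this graph to $G/P_\theta$ is an immersion, which means that
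\begin{align*}
\tf_{\theta'} \cap \pf_\theta = \pf_{\theta'}.
\end{align*}
If $\beta \in \theta' \setminus \theta$, then Lemma~\ref{lem:tangent}(3) gives a non-zero element of $\tf_{\theta'} \cap \gf_{-\beta}$. It lies in $\pf_\theta$ but not in $\pf_{\theta'}$, which is impossible. So $\theta'=\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flag}}

We can assume that $P=P_\theta$. Under either hypothesis $\tf_\theta$ is $P_\theta$-invariant: this is Lemma~\ref{lem:invariant} in the $C^2$ case, and it is part of Lemma~\ref{lem:tangent} when $P_\theta=P_0$. So $\tf_\theta/\pf_\theta$ defines a smooth $G$-invariant distribution $\mathcal{D}$ on $G/P_\theta$, with $\mathcal{D}_x = T_x\Lambda_\theta$ for every $x \in \Lambda_\theta$.

Let $Y_1,Y_2$ be smooth sections of $\mathcal{D}$. They are tangent to the closed $C^1$ submanifold $\Lambda_\theta$, so their flows preserve it. Differentiating the commutator of the flows shows that $[Y_1,Y_2]_x \in \mathcal{D}_x$ for $x \in \Lambda_\theta$. By homogeneity, $\mathcal{D}$ is involutive everywhere.

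Hence $\tf_\theta$ is a subalgebra containing $\pf_\theta$. So $\tf_\theta=\pf_{\theta_1}$ for some $\theta_1 \subset \theta$, and Lemma~\ref{lem:tangent}(2) forces $\tf_\theta=\gf$. Then $\Lambda_\theta$ is open and closed in the connected manifold $G/P_\theta$. \qed

\subsection{Proof of Theorem~\ref{thm:C2}}

Let $\wh{\Gamma}$ be the preimage of $\rho(\Gamma)$ in $\SL^\pm_d(\Rb)$, and let $G$ be the identity component of its Zariski closure. Then $\Gamma_0 = \wh{\Gamma} \cap G$ is a finite index normal subgroup of $\wh{\Gamma}$. It is a non-elementary word hyperbolic group with boundary $\Lambda$, so it acts minimally on $\Lambda$.

By Clifford's theorem, $\Rb^d$ is a direct sum of irreducible $\Gamma_0$-modules. The attracting line of a proximal element of $\Gamma_0$ lies in one of them. By minimality this summand contains $\xi(\Lambda)$, which spans $\Rb^d$ because $\rho$ is irreducible. So $G$ acts irreducibly, and hence is reductive. A matrix commuting with $G$ preserves the attracting line of a proximal element, so it is a real scalar. Thus $G$ is semisimple.

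Choose a loxodromic element $\gamma \in \Gamma_0$, and choose $P_0=MAN$ so that $\gamma=ma$. Since $\gamma$ has infinite order, it is proximal. So the highest restricted weight space $V_\omega$ of $\Rb^d$ is the line $\xi(\gamma^+)$, and the sum of the other weight spaces is $\ker\eta(\gamma^-)$. The stabilizer of $V_\omega$ is some $P_\theta$. The orbit map embeds $G/P_\theta$ in $\Pb(\Rb^d)$, and by minimality it sends $\Lambda_\theta$ onto $\xi(\Lambda)$. So Theorem~\ref{thm:flag} gives
\begin{align*}
\xi(\Lambda) = G \cdot V_\omega.
\end{align*}

In particular, $\xi(\Lambda)$ contains the weight line of each weight in the Weyl orbit of $\omega$. All of these lines except $V_\omega$ lie in $\ker\eta(\gamma^-)$. By transversality, this hyperplane contains only one point of $\xi(\Lambda)$. So the Weyl orbit has at most two elements. Its sum is zero, so it equals $\{\omega,-\omega\}$. Every weight lies in the convex hull of this orbit. Since the representation is faithful, the weights span the dual of the Lie algebra of $A$. Hence $G$ has real rank one.

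A compact connected normal subgroup of $G$ lies in $M$, so it preserves every line in $G \cdot V_\omega$. It acts trivially on each of these lines, and they span $\Rb^d$. So $G$ has no compact factors, and is therefore simple.

Finally, $\Lambda$ is equivariantly homeomorphic to $G/P_0$, the boundary of the symmetric space of $G$. The group $G$ acts properly on the distinct triples of this boundary, while the hyperbolic group $\Gamma_0$ acts cocompactly on them. So the discrete group $\Gamma_0$ is cocompact in $G$. \qed

\end{document}
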